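\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\e}{\mathbf e}
\newcommand{\ep}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\bU}{\mathbf U}
\newcommand{\bT}{\mathbf T}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[]{A Skolem--Mahler--Lech theorem for quantum $q$-series identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the set of $N$ for which a terminating $q$-hypergeometric multisum vanishes at the primitive $N$th roots of unity is eventually periodic. Thus a quantum $q$-series identity or a $q$-congruence which holds for infinitely many $N$ holds on an entire arithmetic progression. We deduce that a nonzero multisum in Habiro's ring vanishes at only finitely many roots of unity. In particular, the Kashaev invariant of every knot is nonzero for all large $N$.
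\end{abstract}

\maketitle

\section{Introduction}

As usual, let
\begin{equation*}
(a;q)_n=(1-a)(1-aq)\cdots(1-aq^{n-1}),
\end{equation*}
and let $\Phi_N(q)$ be the $N$th cyclotomic polynomial. Cohen \cite{Co} observed that when $q$ is a root of unity of order $N$,
\begin{equation}\label{cohen}
\sum_{n\ge0}(q^2;q^2)_nq^{n+1}=
\begin{cases}
\sum_{n\ge0}(-1)^n(q^{-1};q^{-1})_n,&\text{for all $N$},\\
-\sum_{n\ge0}(-q^{-1};q^{-1})_n,&\text{for $N$ even},\\
\sum_{n\ge0}(q;q^2)_n,&\text{for $N$ odd}.
\end{cases}
\end{equation}
Many more of these \emph{quantum $q$-series identities} are now known \cite{BOPR,Lo,LOS}. Dousse and Lovejoy \cite{DL} derived \eqref{cohen} from Bailey pairs and extended each line to a family of multisum identities, again valid for all, all even, or all odd $N$. The $q$-congruences of Guo and Zudilin \cite{GuZ} also hold on residue classes.

There is no evident reason for this pattern. Each $N$ gives a separate statement about a sum of a different length, and one could imagine an identity that holds just for prime $N$, or along some very sparse sequence. In this paper we show that the pattern has no exceptions.

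By a \emph{multisum} we mean a finite $\Q$-linear combination of sequences
\begin{equation}\label{multisum}
f_N(q)=\sum_{k\in\Z^d,\ (k,N)\in\mathcal P}(-1)^{L_0}q^{Q_0}\prod_{i=1}^s(\pm q^{L_i'};q^{b_i})_{L_i}^{\pm1}.
\end{equation}
Here $\mathcal P$ is a rational polyhedron whose slice at each $N$ is bounded, and the $b_i$ are positive integers. The $L_i,L_i'$ are integral affine forms in $(k,N)$ with $L_1,\dots,L_s\ge0$ on $\mathcal P$, and $Q_0$ is an integer-valued quadratic polynomial in $(k,N)$. No denominator may be divisible by $\Phi_N(q)$. At roots of unity Gaussian polynomials can be included by means of the $q$-Lucas theorem, so the identities of \cite{DL} are all identities between multisums.

\begin{theorem}\label{main}
For any multisum $f$, the set of $N$ such that $f_N$ vanishes at the primitive $N$th roots of unity is the union of a finite set and finitely many arithmetic progressions.
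\end{theorem}

\begin{theorem}\label{cong}
For any multisums $f,g$ and any $k\ge1$, the same is true of the set of $N$ such that $f_N(q)\equiv g_N(q)\pmod{\Phi_N(q)^k}$.
\end{theorem}

For series such as $\sum(q;q)_n$, which lie in the Habiro ring $\varprojlim\Z[q]/((q;q)_n)$, more can be said.

\begin{theorem}\label{habiro}
Suppose that the values at roots of unity of two elements of the Habiro ring are given by multisums. If these values agree at infinitely many roots of unity, then the two elements are equal.
\end{theorem}

\begin{theorem}\label{knots}
The Kashaev invariant $\langle\mathcal K\rangle_N$ of any knot $\mathcal K$ is nonzero for all large $N$. For any closed oriented $3$-manifold, the set of levels at which its $SU(2)$ Witten--Reshetikhin--Turaev invariant vanishes is eventually periodic. For an integral homology sphere this set is finite.
\end{theorem}

\noindent Note that the volume conjecture concerns $\log|\langle\mathcal K\rangle_N|$, so its statement presupposes the first assertion.

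Theorem \ref{main} is an analogue of the Skolem--Mahler--Lech theorem on zeros of linear recurrences \cite{Le}. The closest earlier results we know are two. Habiro \cite[Section 6]{Ha1} showed that an element of his ring is zero if it vanishes at the roots of unity of orders $Np^j$, for a fixed prime $p$ and all $j\ge0$. Bilu and Luca \cite{BL} bounded the orders of the roots of unity at which binary polynomial power sums vanish. Our proof is ineffective, and it does not cover arbitrary $q$-holonomic sequences.

The idea is as follows. If $f_N$ vanishes at one primitive $N$th root of unity, then it vanishes at all of them, and so at one very close to a root of unity of order $p^j$. There $f_N$ has an asymptotic expansion in $N$ with finitely many exponentials. The difficulty is that exponentials of equal modulus might cancel along a sparse sequence. But their coefficients involve $p^j$th roots of the units of Calegari, Garoufalidis, and Zagier \cite{CGZ}, and Kummer theory forbids the cancellation. So the whole expansion vanishes, and by Borel summation $f_N$ vanishes on a progression.

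The same radicals are used in \cite{CGZ} to prove one direction of Nahm's conjecture. To obtain the expansion we follow the approach to quantum modularity through state integrals due to Garoufalidis, Kashaev, Wheeler, and Zagier \cite{GK,GW,GZ2}; see \cite{GRW} for the one-dimensional case. We need it in all dimensions and with no nondegeneracy hypothesis, so we prove what we use.

In Section 2 we attach a $q$-difference module to a multisum, and in Section 3 we establish its modular properties. Section 4 treats its behavior near $q=1$. Theorems \ref{main}--\ref{knots} are proved in Section 5.

\section{Multisums and $q$-difference modules}

Put $\e(x)=e^{2\pi ix}$ and $q=\e(x)$. For $x=a/N$ in lowest terms with $N>0$, write $f(x)=f_N(q)$. A \emph{class} is a residue class of the pair $(a,N)$, and a \emph{torsion function} is a function $\e(rx+s)$ with $r,s\in\Q$.

\begin{lemma}\label{normal}
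There is an $M$ such that, on each class modulo $M$, $f(x)$ is a linear combination over $\Q(\mu_M)[\e(\pm x/M),N^{-1}]$ of sums
\begin{equation}\label{normalform}
\sum_{0\le k_1,\dots,k_d<N}q^{Q(k)/2}\prod_{i=1}^d\Upsilon_i^{k_i}(c_iq;q)_{k_i}^{e_i}.
\end{equation}
Here $Q$ is an even symmetric integer matrix, $e_i\in\{0,\pm1\}$, the $\Upsilon_i$ and $c_i$ are torsion functions, and either $c_i=1$ or $c_i^N\ne1$.
\end{lemma}

\begin{proof}
We refine the class whenever necessary. Write $(\pm q^{L'};q^b)_L=\prod_{\omega^b=\pm1}(\omega q^{L'/b};q)_L$, and split $k$ into residue classes to a suitable even modulus. The quadratic part of the exponent then has the required form, and each factor is a product $\prod_{L'<i\le L''}(1-cq^i)$ with $c=\e(rx+s)$.

The number $c^N$ is constant on the class. If $c^N=1$, choose integers with $a\bar a+N\bar N=1$. Then $c=q^{i_0}$ for the integer $i_0=r+N(s\bar a-r\bar N)$, and $s\bar a-r\bar N$ is constant modulo $1$. So we may shift $i$ and take $c=1$.

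We have $k=O(N)$. Add slack variables for the inequalities. Then split the sum so that each variable, and each $L'$ and $L''$, stays in one interval $[tN,(t+1)N)$. The product above becomes a power of $1-c^N$ times $(cq;q)_{k''}/(cq;q)_{k'}$, where $k',k''$ are the residues of $L',L''$. Now all variables range over $[0,N)$, subject to linear equations $E=0$ with $|E|<M'N$ for a fixed $M'$. The indicator function of $E=0$ is the average of
\[
\e\bigl(E\cdot(lx+(ix+i')/M')\bigr)\qquad(0\le l<N,\ \ 0\le i,i'<M').
\]
Inserting it, with $l$ as a new summation variable, gives the result.
\end{proof}

Fix a class. Put the variables of all the sums \eqref{normalform} side by side, so that $d$ is now their total number and $Q$ is block diagonal. To the $i$th variable attach four linear forms $\ell_j=t_i+\alpha_j$ with signs $\delta_j=1,1,-1,-1$. If $e_i\ne0$, attach a fifth with sign $-e_i$. Number the forms $1,\dots,n$, and let $i(j)$ be the variable of $\ell_j$. For $j\le d$ we take $i(j)=j$, $\delta_j=1$, and $\alpha_j=0$. The other $\alpha_j$ are free parameters.

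Our model is the integral
\begin{equation}\label{integral}
Z(v)=\int\prod_{j=1}^nG(\ell_j)^{\delta_j}\,\e\Bigl(\frac{Q(t)/2+\eta\cdot t}{x}\Bigr)dt,\qquad v=(\eta,\alpha)\in\C^d\times\C^{n-d},
\end{equation}
where $G(s)=(1-\e(s))G(s+x)$. Let $U_i=\e(v_i)$, let $T_i$ shift $v_i$ by $x$, and let $\cD$ be the $\Q[q^{\pm1}]$-algebra generated by the $U_i^{\pm1}$ and $T_i^{\pm1}$. Under \eqref{integral}, multiplying $\prod G(\ell_j)^{\delta_j}$ by $\e(t_i)$ corresponds to $T_i$, and shifting $t_i$ by $x$ in it corresponds to $q^{Q_{ii}/2}U_i^{-1}T^{-Q_i}$. Hence multiplication by $\e(\ell_j)$ and the shift of $\ell_j$ by $x$ correspond to monomials $X_j$ and $Y_j$, which also generate $\cD$. Define
\[
\cM=\cD\Big/\sum_j\cD L_j,\qquad L_j=\begin{cases}1-(1-X_j)Y_j,&\delta_j=1,\\Y_j-(1-X_j),&\delta_j=-1.\end{cases}
\]
Each $g\in\cM$ multiplies the integrand by a rational function $r_g$ of $q$ and the $\xi_j=\e(\ell_j)$. The classes $g_k$ of the $T^k$ generate $\cM$ over $\Q[q^{\pm1},U^{\pm1}]$.

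Let $\Lambda=\bigoplus\Lambda_j$ be the lattice of monomials in the pairs $X_j,Y_j$, and let $\pi:\Lambda\to\Z^n$ give the exponent of $T$. The kernel of $\pi$ is Lagrangian for the commutator form. Let $\Delta_j\subset\Lambda_j\otimes\R$ be the Newton triangle of $L_j$, and put $\Delta=\pi(\sum\Delta_j)$. The next proof adapts the shrinking of polytopes in \cite{SV}.

\begin{lemma}\label{window}
There is a finite set $\mathfrak B\subset\Z^n\setminus\{0\}$ with the following property. Let $\cR$ be $\Q[q^{\pm1},U^{\pm1}]$ with all $1\pm q^lU^\beta$ inverted $(l\in\Z$, $\beta\in\mathfrak B)$. Then for generic $c\in\R^n$, the $g_k$ with $k\in c+\Delta$ generate $\cM\otimes\cR$.
\end{lemma}

\begin{proof}
Dilate each $\Delta_j$ by $\rho$ about its centroid, and call the results $\Delta_j^\rho$ and $\Delta^\rho$. Let $k$ lie on the boundary of $c+\Delta^\rho$ with $\rho>1$. By induction it suffices to express $g_k$ through \emph{lower} generators, that is, those indexed by interior points.

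Since $c$ is generic, all lattice points on this boundary lie inside a single facet. Its equation pulls back to an integral linear form on $\Lambda$, which is maximal on a face $F_j$ of each $\Delta_j^\rho$. Write $k=c+\pi(\sum p_j)$ with $p_j\in F_j$. If some $F_j$ is a vertex, place $\Delta_j$ in that corner of $\Delta_j^\rho$. The corresponding multiple of $L_j$ expresses $g_k$ through two lower generators.

Otherwise, the linear form is pairing with a nonzero vector $\sum w_j\in\ker\pi$, which is the exponent of a monomial $U^\beta$. Each $w_j$ is either zero or parallel to the edge $F_j$. Modulo lower generators, $L_j$ lets $p_j$ jump one lattice step within $F_j$, at the cost of a factor $\pm q^l$. Now slide each $p_j$ to $p_j-tw_j$ for $0\le t\le1$, which does not change $\pi(\sum p_j)$. Jump whenever $p_j$ would leave a fixed unit segment of $F_j$. At $t=1$ each $p_j$ is back at its start, and the jumps add up to $\sum w_j$. Hence $(1\pm q^lU^\beta)g_k$ is a combination of lower generators for some $l$.
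\end{proof}

On $\cV=(\C\setminus\{0,1\})^n$ define, for $i\le d<j$,
\begin{equation}\label{UT}
\bU_i=z^{-Q_i}\prod_{i(l)=i}(1-z_l)^{\delta_l},\qquad\bU_j=z_j/z_{i(j)},\qquad\bT_i=z_i,\qquad\bT_j=(1-z_j)^{-\delta_j}.
\end{equation}
These are obtained from the $z_j$ and $1-z_j$ by a unimodular monomial substitution. The first paragraph of the proof of Lemma \ref{limit} shows that $\bU$ is dominant. Let $r$ be its degree.

Let $\zeta$ have order $N$. Then $\cM$ specializes at $q=\zeta$ to $\C[\xi_j^{\pm1},(1-\xi_j^N)^{-1}]$, and $U^N,T^N$ act on this as $\bU,\bT$ with $z_j=\xi_j^N$. For $i\le d$ the operator $U_i$ is a twisted rotation of $\e(t_i)$ by a primitive $N$th root of unity. So wherever $\bU$ is finite and \'etale over $U^N$, the fiber of $\cM$ at $(\zeta,U)$ is a sum of $r$ lines, one for each $z\in\bU^{-1}(U^N)$.

We deform these lines by formal Gaussian integration, as in \cite{DG,GZ1}. Let $x_0=a/N$ and $\zeta=\e(x_0)$, and put
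\begin{equation}\label{local}
\hbar=2\pi iN^2(x-x_0),\qquad u=2\pi iNv.
\end{equation}
Choose $Z_j=\log z_j$ and $Z_j'=\log(1-z_j)$ so that \eqref{UT} gives $\log\bU=u$. With the branch $d\Li_2(z_j)=-Z'_j\,dZ_j$, the function
\[
V=\sum_j\delta_j\Li_2(z_j)+\tfrac12Q(Z_1,\dots,Z_d)+\sum_{i\le d}u_iZ_i
\]
satisfies $dV=\log\bT\cdot du$.

In \eqref{integral}, replace $G$ by the Euler--Maclaurin expansion of $(\xi;q)_\infty$. This is $e^{\Li_2(\xi^N)/\hbar}\phi(\xi)$ times a series $1+O(\hbar)$ with coefficients in $\Q(\zeta,\xi)$, where
\[
\phi(\xi)=\prod_{k=0}^{N-1}(1-\zeta^k\xi)^{1/2-k/N}.
\]
Put $\e(t)=\zeta^ke^{Z/N}$, and replace the kernel by $\zeta^{Q(k)/2}e^{(Q(Z)/2+u\cdot Z)/\hbar}$. Insert $r_g$, expand the integral over $Z$ formally at the critical point $z$, and sum over $k\in(\Z/N\Z)^d$. Omitting a factor which depends only on $\hbar$ and $N$, we obtain $e^{V(u)/\hbar}\psi_z(g)$. Here $\psi_z(g)$ is a power series in $\hbar$ with constant term
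\begin{equation}\label{leading}
\mathrm{Hess}^{-1/2}\prod_j\phi(\xi_j)^{\delta_j}\cdot\cS(g),
\end{equation}
where $\mathrm{Hess}$ is the Hessian of the phase, a rational function on $\cV$, and
\begin{equation}\label{cyclic}
\cS(g)=\sum_{k\bmod N}r_g\bigl(\zeta,(\zeta^{k_{i(j)}}\xi_j)_j\bigr)\,\zeta^{Q(k)/2}U^k\xi^{Qk}\prod_j(\xi_j;\zeta)_{k_{i(j)}}^{-\delta_j}.
\end{equation}
In this formula $\xi_i$ is any $N$th root of $z_i$ for $i\le d$, and $\xi_j=U_j\xi_{i(j)}$ for $j>d$. The higher coefficients are the same prefactor times rational functions of $\xi,U$ over $\Q(\zeta)$. Other choices of roots and logarithms only permute the $N^d$ critical points, so $\psi_z$ is well defined up to a root of unity.

Formal Gaussian integrals are invariant under translation. Hence $\psi_z$ is linear over $\Q[q^{\pm1},U^{\pm1}]$, and $e^{V/\hbar}\psi_z$ is a formal solution of $\cM$. Its constant term is nonzero, since inserting powers of the $\e(t_i)$ gives the finite Fourier transform of a nonzero function. So the $r$ constant terms are dual to the $r$ lines.

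Localize $\cR$ at the complement of the union of the primes $(\Phi_N(q))$. This gives a principal ideal domain. Over it $\cM$ is finitely generated, has fibers of dimension $r$, and has rank at least $r$. So it is free of rank $r$. Fix a basis $\mathbf b_1,\dots,\mathbf b_r\in\cM$, and regard solutions as column vectors. Define $A_k(x,v)$ by $T^k\mathbf b=A_k\mathbf b$. Then
\begin{equation}\label{shift}
A_k(x,v)\psi_z(x,v)=\omega\,e^{(V(u+k\hbar/N)-V(u))/\hbar}\,\psi_z(x,v+kx),
\end{equation}
with $\omega$ a root of unity. If $k\in N\Z^n$, we identify $v+kx$ with $v+k(x-x_0)$, and then $\omega=1$.

\begin{lemma}\label{dual}
There is a matrix $P(x,v)\in GL_r(\Q(q,U))$ with
\[
A_k(x,v)^{\mathsf T}P(x,v+kx)A_{-k}(-x,v)=P(x,v)\qquad(k\in\Z^n).
\]
\end{lemma}

\begin{proof}
The Koszul complex of the $L_j$ is a tensor product of resolutions in one variable. Hence $\mathrm{Ext}^n_{\cD}(\cM,\cD)=\cD/\sum L_j\cD$. Make this a left module by the anti-automorphism which fixes $q,U$ and inverts $T$. This map takes the $L_j$ to the relations for $q^{-1}$, up to conjugation by a monomial. So the result is the module $\cM$ for $q^{-1}$. On the other hand, over $\Q(q,U)$ the module $\cM$ is finite-dimensional. The Koszul resolution for the action of $T_1,\dots,T_n$ then identifies $\mathrm{Ext}^n$ with the contragredient of $\cM$.
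\end{proof}

Fix a generic $v_1\in\Z^n$. A \emph{plane} is a set
\[
v=v'x+v''+\theta v_1\qquad(x,\theta\in\C),
\]
with $v',v''\in M^{-1}\Z^n$. It is \emph{standard} if $v',v''\in[0,1)^n$. Near $x_0=a/N$ we use the coordinates $\hbar$ and $\ep=2\pi iN\theta$ on it, so that
\[
u=u_0+\ep v_1+\hbar v'/N,\qquad u_0\in2\pi iM^{-1}\Z^n.
\]

Finitely many polynomials in $U^N$, or in $q$ and $U$ with no factor $\Phi_N(q)$, together with the binomials of Lemma \ref{window}, cut out the points where $\bU$ is not finite \'etale or $\mathbf b$ is not a basis. We take $v_1$ to separate the monomials of each. Then, for every $x_0$, the points with $\hbar=0$ and $\ep\ne0$ small avoid this locus. Over them lie $r$ \emph{arcs} $z^\sigma(\ep)$, which are Puiseux series.

Only finitely many arcs occur, for all planes, all $x_0$, and all classes. Their coefficients lie in a number field $K\supset\mu_M$, which we will enlarge finitely many times. Put $V_\sigma(\ep)=V(u_0+\ep v_1)$, and write the formal solution on the plane as $e^{V_\sigma(\ep)/\hbar}\psi_\sigma(\hbar,\ep)$. Since $dV=\log\bT\cdot du$, for some $e\geq1$ we have
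\begin{equation}\label{Vshape}
V_\sigma(\ep)-V_\sigma(0)\in\Q\,\ep\log\ep+\ep\,\C[[\ep^{1/e}]].
\end{equation}

Let $J_\sigma(x_0)=\psi_\sigma(0,\ep)$. This is $\bT^{v'/N}$ times \eqref{leading}. Each term of \eqref{leading} is a root of unity times $\mathrm{Hess}^{-1/2}r_g\prod\phi(\zeta^{k_{i(j)}}\xi_j)^{\delta_j}$, and $|\ord\phi(\xi)|\le\frac12|\ord(1-\xi^N)|$. Therefore
\begin{equation}\label{bounded}
\text{for a fixed plane and fixed $g$, $\ord_\ep J_\sigma(x_0)(g)$ is bounded below uniformly in $x_0,\sigma$.}
\end{equation}
A \emph{unit} will mean a Puiseux series of order $0$.

\begin{lemma}\label{limit}
For each class there are a plane $\Pi$, an arc $\tau$, a number $e_0$, and an element $\mathfrak g$ of $\cM\otimes K[\e(\pm x/M),N^{-1},\ep]$ such that, for all $x$ in the class,
\begin{equation}\label{fvalue}
J_\tau(x)(\mathfrak g)=\ep^{e_0}\cdot\text{\rm unit}\cdot(f(x)+O(\ep)).
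\end{equation}
At any rational point of any plane over which $\tau$ lies, $J_\tau=\ep^{e_1}\cdot\text{\rm unit}\cdot\cS$. Here $\cS$ has entries in $K(\mu_\infty)((\ep))$, and $e_1$ is bounded for a fixed plane.
\end{lemma}

\begin{proof}
Choose $\Pi$ so that at $\theta=0$ we have $U_i=\Upsilon_iq^{-\sum_lQ_{il}}$ for $i\le d$, $U_j=c_{i(j)}$ for the fifth forms, and $U_j=1$ otherwise. Put $z_i=e^{\ep s_i}$ for $i\le d$. Let $\alpha,\alpha',\alpha''$ be the coordinates of $v_1$ at the second, third, and fourth forms of the variable $i$. After dividing by $\ep^2$, the equation for $\bU_i$ reduces at $\ep=0$ to
\[
s_i(s_i+\alpha)=C(s_i+\alpha')(s_i+\alpha'')
\]
with a constant $C$, or else to $(s_i+\alpha')(s_i+\alpha'')=0$. For generic $v_1$ there is a simple root with $s_i+\alpha''\ne0$. The implicit function theorem gives a holomorphic arc $\tau$, which lies in $\cV$ for $\ep\ne0$. As $v_1$ is an arbitrary generic direction, $\bU$ is dominant.

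Along $\tau$ all $z_j$ tend to roots of unity, which gives the last assertion. On $\Pi$, choose $\xi_i\to\zeta$. The four auxiliary Pochhammer symbols of each variable cancel in the limit, so $\cS(1)$ tends to the product of all the sums \eqref{normalform}. Let $\ell_j$ be the fourth form of the variable $i$. Inserting $-(s_i(0)+\alpha'')\ep N^{-1}Y_j^{-1}$ multiplies the summand by a factor which tends to $1$ if $k_i=0$ and to $0$ otherwise. So we can extract each sum \eqref{normalform} by setting the variables of the others to zero. A linear combination of such insertions gives $\mathfrak g$ with $\cS(\mathfrak g)\to f(x)$.

Finally, $\prod\phi(\xi_j)^{\delta_j}$ has order $(1/N-1/2)\sum\delta_j\ord(1-z_j)$, which is $0$ by \eqref{UT}. The factor $\bT^{v'/N}$ is a unit, because $v'_j=0$ whenever $j>d$ and $z_j\to1$. Hence $e_0=-\frac12\ord\mathrm{Hess}$.
\end{proof}

We end the section with the arithmetic input. Let $B(K)$ be the Bloch group, and let $D_\zeta(\xi)=\prod_{k=1}^{c-1}(1-\zeta^k\xi)^k$ for $\zeta$ of order $c$. Calegari, Garoufalidis, and Zagier \cite[Theorem 1.2 and Section 2]{CGZ} prove the following for $c$ prime to a certain integer depending on $K$. For $\sum n_i[z_i]\in B(K)$, the product $\prod(D_\zeta(z_i^{1/c})/D_\zeta(1))^{n_i}$ is a $c$th power in $K(\zeta,K^{1/c})$ times an element of $K(\zeta)^\times$. This defines an injection of $B(K)/cB(K)$ into the $\chi^{-1}$-eigenspace of $K(\zeta)^\times/K(\zeta)^{\times c}$, where $\chi$ is the cyclotomic character.

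\begin{lemma}\label{kummer}
Let $p$ be a prime, large in terms of $K$, and let $H=K(\mu_\infty,K^{1/p^\infty})$. At a point $x_0$ with denominator $c=p^j>1$, each $\psi_\sigma$ is a constant $\kappa_\sigma$ times a series with coefficients in $H$, where $\kappa_\sigma^c\in H^\times$. If $V_\sigma(0)-V_{\sigma'}(0)\notin\pi^2\Q$, then $\kappa_\sigma/\kappa_{\sigma'}\notin H$.
\end{lemma}

\begin{proof}
Enlarge $K$ to contain the leading coefficients of $\mathrm{Hess}^{1/2}$, $(1-z_j)^{1/2}$, and $\bT_j^{1/M}$ on all arcs. We have $\phi(\xi)^c=(1-\xi^c)^{c/2}/D_\zeta(\xi)$. So we may take $\kappa_\sigma^{-c}$ to be the leading coefficient of $\prod D_\zeta(\xi_j)^{\delta_j}$. Since $D_\zeta(1)^2$ is $c^c$ times a root of unity, the factors with $z_j(0)\in\{0,1,\infty\}$ contribute $c$th powers in $H$. Let $\Xi_\sigma=\sum\delta_j[z_j(0)]$, summed over the other $j$.

The expression
\[
Z\wedge Z'-2\pi i\wedge\frac{2\Li_2(z)+ZZ'}{2\pi i}\in\textstyle\bigwedge^2_\Q\C
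\]
does not depend on the branches, and it satisfies the five-term relation \cite{DS}. Evaluate it on the constant terms of the expansions of $Z_j,Z'_j,\Li_2(z_j)$ in $\ep^{1/e}$ and $\log\ep$. The result is zero if $z_j(0)\in\{0,1,\infty\}$. Now sum over $j$ with the signs $\delta_j$. By \eqref{UT} and $u_0\in2\pi i\Q^n$, the sum is $-2\pi i\wedge V_\sigma(0)/\pi i$.

It follows that a fixed multiple of $\Xi_\sigma$ lies in $B(K)$. It also follows that $\Xi_\sigma-\Xi_{\sigma'}$ is not torsion if $V_\sigma(0)-V_{\sigma'}(0)\notin\pi^2\Q$. In that case, as $B(K)$ is finitely generated, the fixed multiple of this difference is nonzero modulo $p$ for large $p$.

By the theorem quoted above, a fixed power of $\kappa_\sigma/\kappa_{\sigma'}$ then lies in $y^{1/c}H^\times$, where $y\in K(\zeta)$ is nontrivial in the $\chi^{-1}$-eigenspace. The Galois group of $K(\zeta,y^{1/c})/K$ has a chief factor of order $p$ on which the group acts by $\chi^2$. On chief factors of order $p$ in finite quotients of $\mathrm{Gal}(H/K)$, the action is by $1$ or $\chi$. For $p\ge5$ these characters are distinct, so $y^{1/c}\notin H$.
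\end{proof}

\section{State integrals}

Let $\gamma\in SL_2(\Z)$ have automorphy factor $j(x)$, positive at $x_0\in\Q$. Put $(x',v')=(\gamma x,v/j(x))$. An \emph{intertwiner} for $\gamma$ at $x_0$ is a nonzero $r\times r$ matrix $W(x,v)$, meromorphic for $x$ near $x_0$ and $v\in\C^n$, such that
\[
W(x,v+kx+l)A_k(x,v)=A_{k'}(x',v')W(x,v)\qquad(k,l\in\Z^n),
\]
where $kx+l=j(x)(k'x'+l')$. The coordinates \eqref{local} at $x_0$ and $\gamma x_0$ are related by
\begin{equation}\label{flow}
(\hbar',u')=\frac{(\hbar,u)}{1+\lambda\hbar/2\pi i}
\end{equation}
for a rational number $\lambda$.

\begin{proposition}\label{rigid}
An intertwiner is invertible, and it is unique up to a function of $x$. It carries formal solutions to formal solutions. More precisely, on any plane,
\begin{equation}\label{star}
W\psi_\sigma(\hbar,\ep)=c(\hbar)\,\omega_\sigma\,e^{V_\sigma(\ep')/\hbar'-V_\sigma(\ep)/\hbar}\,\psi'_\sigma(\hbar',\ep'),
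\end{equation}
where $c\in\C((\hbar))^\times$ does not depend on $\sigma$, and the $\omega_\sigma$ are roots of unity.
\end{proposition}

\begin{proof}
The shift of $u_i$ by $\hbar$ is a lattice translation, and it corresponds to the shift of $u_i'$ by $\hbar'$. So by \eqref{shift}, the matrix of $W$ in the two bases $e^{V/\hbar}\psi_z$ is invariant under these shifts. If an entry $(z,z')$ is nonzero, its leading coefficient gives $\bT(z)=\bT(z')$, so $z=z'$. A diagonal entry is a Laurent series in $\hbar$ which is invariant under the shifts, so it does not depend on $u$.

The covering of $\cV$ on which the logarithms are defined is connected, and it contains a point over every pair $(z,u)$ with $\bU(z)=e^u$. Analytic continuation therefore shows that the diagonal entries agree, for suitable choices of branches. This gives invertibility. Applied to the quotient of two intertwiners, it gives uniqueness.

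The Taylor coefficients of $W/c(\hbar)$ are holomorphic wherever both bases are. So $W$ restricts to any plane, and we obtain \eqref{star}. Another choice of branch changes $V_\sigma$ by an element of $2\pi i\Z\,\ep+\pi^2\Q$, by the proof of Lemma \ref{kummer}. By \eqref{flow}, this affects only $\omega_\sigma$.
\end{proof}

By \eqref{shift}, formula \eqref{star} remains true if $W$ is composed with a lattice translation of the plane, acting by $A_k$. Except for a discrete set of $x_0$, the series $c$ has order $0$. Setting $\hbar=0$ then gives
\begin{equation}\label{star0}
W(x_0)J_\sigma(x_0)=\text{unit}\cdot J_\sigma(\gamma x_0).
\end{equation}

To construct intertwiners we take $G$ in \eqref{integral} to be Faddeev's quantum dilogarithm \cite{Fa}, the continuation of
\[
G(s)=\frac{(\e(s);q)_\infty}{(\tilde q\,\e(s/x);\tilde q)_\infty},\qquad\tilde q=\e(-1/x).
\]
We use the following standard properties, for $x$ near $\R_{>0}$. It satisfies
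\[
G(s)=(1-\e(s))G(s+x)=(1-\e(s/x))G(s+1).
\]
Its zeros lie at $-\Z_{\ge0}-x\Z_{\ge0}$ and its poles at $\Z_{\ge1}+x\Z_{\ge1}$. Put $s_0=(1+x)/2$, and consider a line $s=a+i\sqrt x\,y$ passing between the zeros and the poles. On it $\log G$ is bounded for $y\ge0$, and $\log G+\pi i(s-s_0)^2/x$ is bounded for $y\le0$. The bounds are $O(1/|x|)$ as $x\to0$ in a narrow sector, uniformly for $a$ in compact subsets of $(0,1)$.

Thus for $x>0$ the function $G(s)^{\delta}\e(cs/x)$ decays exponentially on $\operatorname{Re}s=a$ provided that
\[
c>0,\quad a<2s_0,\quad a-c>s_0\quad(\delta=1),\qquad\qquad c>0,\quad a>0,\quad a+c<s_0\quad(\delta=-1).
\]
These open triangles are translates of the interiors of $s_0\Delta_j$; compare \cite{AK}. Hence \eqref{integral}, taken over a translate of $i\sqrt x\,\R^d$, converges when $\operatorname{Re}v$ lies in the interior of a translate of $s_0\Delta$. We call this region the \emph{tube}. The integral is holomorphic in $(x,v)$. It is not identically zero, being a Fourier transform. On compact subsets of the tube it is $e^{O(1/|x|)}$ as $x\to0$ in a narrow sector.

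\begin{proposition}\label{exist}
For every $x_0\in\Q$ there is an intertwiner at $0$ for some $\gamma$ with $\gamma0=x_0$. There is also one at $0$ for $x\mapsto x/(1+x)$.
\end{proposition}

\begin{proof}
Let $x$ be near a point of $(0,1)$. Let $\widehat\cM$ be the copy of $\cM$ with $(x,v)$ replaced by $(1/x,v/x)$. We first continue $Z$ to a meromorphic solution of $\cM\otimes\widehat\cM$.

Let $\mathcal G$ be the span of the exponentials of quadratic polynomials on $\C^n$ which have Gaussian decay along $i\sqrt x\,\R^n$. Every translate of $\prod G(\ell_j)^{\delta_j}$, times the exponential of a linear form, defines a linear form on $\mathcal G$. For this we integrate over a translate of $i\sqrt x\,\R^n$ which keeps the poles of each factor on one side. The transform \eqref{integral} is multiplication by a Gaussian of modulus one followed by a partial Fourier transform, so it acts on $\mathcal G^*$. This gives a map $\mathbf Z:\cM\otimes\widehat\cM\to\mathcal G^*$ which is linear over both copies of $\cD$.

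Fix a translate of $i\sqrt x\,\R^n$ in the $v$-space. If $v+kx+l$ stays in the tube along it, then $\mathbf Z(g_k\otimes\hat g_l)$ is integration against $Z(v+kx+l)$. Since $x<s_0$, the tube contains a translate of $x\Delta$. So by Lemma \ref{window}, each element of $\cM\otimes\widehat\cM$ becomes a combination of such elements after multiplication by a product of binomials. Dividing by that product assigns to the element a meromorphic function near the contour. A function of exponential growth is determined by its integrals against $\mathcal G$. Hence these functions are well defined, they glue by Cauchy's theorem, and they satisfy all the difference equations. They are meromorphic in $x$ as well.

Let $\mathcal Z(x,v)$ be the matrix of the functions attached to $\mathbf b_i\otimes\hat{\mathbf b}_j$. Then
\[
\mathcal Z(x,v+kx+l)=A_k(x,v)\,\mathcal Z(x,v)\,A_l(1/x,v/x)^{\mathsf T}.
\]
By Lemma \ref{dual},
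\begin{equation}\label{WS}
W_S=\mathcal Z(x,v)P(1/x,v/x)
\end{equation}
is an intertwiner from $-1/x$ to $x$. Likewise $P(x,v)^{-1}\mathcal Z(x,v)^{-\mathsf T}$ is one from $1/x$ to $-x$. With their inverses, these give intertwiners for $x\mapsto-1/x$ at every rational point other than $0$ and $\pm1$. The identity matrix serves for $x\mapsto x+1$.

The nearest integer continued fraction never inverts at $\pm1$, which proves the first assertion. For the second, compose along
\[
x\mapsto x+2\mapsto\frac{-1}{x+2}\mapsto\frac{x+1}{x+2}\mapsto-\frac{x+2}{x+1}\mapsto\frac x{x+1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lines}
Consider a germ of a curve at $(\hbar,\ep)=(0,0)$ in a plane, and suppose that it is not a line. At its generic point $\cM$ is locally free, and any intertwiner is a holomorphic isomorphism between the duals of $\cM$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the union of the hyperplanes $2\beta\cdot v\in x\Z+\Z$ with $\beta\in\mathfrak B$. Off $\mathcal H$, the module $\cM$ agrees with the finitely generated submodule of Lemma \ref{window}. Let $\Sigma$ be the proper analytic set on which the assertion fails for this submodule. Then $\Sigma\setminus\mathcal H$ is invariant under $v\mapsto v+kx+l$.

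For real irrational $x$ these translations are dense in $\R^n$. So the slice of $\Sigma$ at such an $x$ either lies in $\mathcal H$ or is all of $\C^n$. The latter happens only for a discrete set of $x$. Our curve meets $\mathcal H$ in a countable set, and it has uncountably many points with $x$ real. Hence it is not contained in $\Sigma$.
\end{proof}

\section{The expansion at $q=1$}

In this section we work at $x_0=0$ on a standard plane. Put $X=1/x$ and $\varpi=\ep/\hbar$. The map \eqref{flow} is $X\mapsto X+\lambda$ with $\varpi$ fixed.

Choose one representative $V$ of each class modulo $\pi^2\Q$ that contains some $V_\sigma(0)$. Change each $V_\sigma$ by a constant so that $V_\sigma(0)$ is this representative. This affects only the $\omega_\sigma$ in \eqref{star}. Let $\psi_\sigma^*$ be the dual basis, and for $\lambda\in\Q$ put
\[
F_\lambda=\sum_\sigma e^{V_\sigma(\ep')/\hbar'-V_\sigma(\ep)/\hbar}\,\psi_\sigma(\hbar',\ep')\,\psi^*_\sigma(\hbar,\ep).
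\]

If $M\mid m$, then $X\mapsto X+m$ preserves the plane up to a lattice translation. Proposition \ref{exist} gives a matrix $B(\hbar,\ep)$ of meromorphic germs for this map. Take $m$ so divisible that all $\omega_\sigma$ equal $1$, for all standard planes and classes. After dividing by a Laurent polynomial in $\hbar$, we have
\begin{equation}\label{B}
B=c(\hbar)F_m,\qquad c=1+O(\hbar^2).
\end{equation}
Regard \eqref{WS} as a function of $X$ and $\varpi$, with $X$ large in a narrow sector. By uniqueness there is a scalar function $s(X)$ with
\begin{equation}\label{three}
W_S(X+m,\varpi)=s(X)\,B\,W_S(X,\varpi).
\end{equation}

Let $\mathsf B$ be the operator $y\mapsto B^{-1}y(\hbar',\ep')$, and let $E=\hbar\partial_\hbar+\ep\partial_\ep$. Let $\pi_V$ be the projector onto the $\psi_\sigma$ with $V_\sigma(0)=V$. Let $\Theta$ be the connection along $E$ which kills every $e^{(V_\sigma(\ep)-V_\sigma(0))/\hbar}\psi_\sigma$.

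\begin{proposition}\label{lattice}
There is a free $\C\{\hbar,\ep\}$-module $\cE$ of rank $r$, consisting of vectors of meromorphic germs, in a basis of which $B$ is holomorphic and invertible at the origin. Its completion $\widehat\cE$ is defined over $K$. It is stable under the $\pi_V$, the $F_\lambda$, and $\hbar\Theta$, and $\hbar\Theta$ is nilpotent modulo $(\hbar,\ep)$. After inverting all linear forms, $\cE$ is also stable under $T^{\pm v_1}$.
\end{proposition}

\begin{proof}
Let $\cE_0$ be dual to the module generated by the elements in Lemma \ref{window}. We claim that the $\mathsf B^k\cE_0$ with $k\ge0$ have a common denominator.

Along a curve which is not a line there are no poles, by Lemma \ref{lines}. Along $\hbar=0$ there are none, by \eqref{B}. Each line $\varpi=\text{const}$ is preserved by $X\mapsto X+m$, so only finitely many such lines can carry poles. By \eqref{three}, the $k$th iterate of $B$ is a function of $X$ times $W_S(X+km)W_S(X)^{-1}$. The orders of $W_S^{\pm1}$ along such a line do not depend on $X$. This proves the claim.

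Let $\cE$ be the reflexive hull of $\sum_k\mathsf B^k\cE_0$. It is free, because the ring is regular local of dimension two. By \eqref{B} and \eqref{Vshape}, the eigenvalues of $\mathsf B$ on $\hbar=0$ tend to the numbers $e^{-mV/2\pi i}$ as $\ep\to0$. These are nonzero, so $B$ is invertible at the origin. They are also distinct for distinct $V$.

Take the Jordan decomposition of $\mathsf B$ on each $\widehat\cE/(\hbar,\ep)^k\widehat\cE$. In the limit the spectral projectors are linear over $\C[[\hbar,\ep]]$. They commute with $\mathsf B$ and agree with the $\pi_V$ on $\hbar=0$, so they equal the $\pi_V$. After removing the scalar $c$ from \eqref{B}, the logarithm of the unipotent part is $-m\hbar\Theta/2\pi i$. Indeed, their exponentials agree at all integer multiples, and each coefficient is a polynomial in the multiplier. Exponentiating gives the $F_\lambda$.

Thus $\widehat\cE$ is the smallest reflexive module containing $\cE_0$ and stable under the $\pi_V$ and $\hbar\Theta$. These operators are defined over $K$, since the $\psi_\sigma$ and the $V_\sigma-V_\sigma(0)-\ep V_\sigma'$ are. Hence so is $\widehat\cE$. The last assertion holds because $\cE=\cE_0$ away from lines.
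\end{proof}

The next result excludes factors such as $e^{\sqrt X}$ from the asymptotic expansions. The use of convexity along monomial valuations follows Kedlaya \cite{Ke}.

\begin{proposition}\label{regular}
The connection $\Theta$ has a regular singularity on $(\widehat\cE/\ep\widehat\cE)[1/\hbar]$.
\end{proposition}

\begin{proof}
Write $h=\hbar$ and $T=T^{v_1}$. The operator $T$ is semilinear for $\ep\mapsto\ep+h$. It commutes with $\Theta$, as it fixes the formal solutions.

\emph{Exponents.} For $0<s<1$, give $h^i\ep^j$ the \emph{size} $-i-sj$. Complete the fraction field of $\C[[h,\ep]]$ for this valuation, and let $F$ be a large enough finite extension. If $s$ is irrational, $F$ is obtained by adjoining roots of $h$ and $\ep$. If $s$ is rational, put $w=\ep h^{-s}$. Then $F$ consists of Laurent series in a root of $h$ whose coefficients are algebraic functions of $w$.

Consider a module of rank one over $F$ on which $T$ acts by $t$. Commutation of $\Theta$ and $T$ says that a certain $1$-form is closed. Its homogeneous terms of positive size are exact, by Euler's identity. So up to terms of size $\le0$ the module is generated by $e^\varphi$, where
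\begin{equation}\label{exponent}
\varphi\in(\ep/h)\log t+F,\qquad h\partial_\ep\varphi-\log t\ \text{ has negative size}.
\end{equation}

In higher rank we run the usual proof of Turrittin's theorem. Twist by a root of the determinant. If the leading terms of the eigenvalues of $T$, computed with a cyclic vector, are not all equal, then the module splits by Hensel's lemma. Otherwise twist them to $1$, so that $L=(\ep/h)\log T$ is a connection along $\ep\partial_\ep$. If $\Theta$ or $L$ has positive spectral size, then its leading eigenvalues are not all equal, since the trace vanishes. So the module splits again.

By induction, $\widehat\cE\otimes F$ is a direct sum of twists, by elements $e^\varphi$ as in \eqref{exponent}, of modules on which $\Theta$ and $L$ have spectral size $\le0$. We call these $\varphi$ the \emph{exponents at $s$}.

For each $\delta>0$ there is then a basis, algebraic over $\C(h,\ep)$, in which the operators agree with the diagonal ones up to size $\delta$. Conversely, such a basis determines the exponents up to size $\delta$. These finitely many inequalities persist for nearby $s'$. Hence, up to terms of arbitrarily small positive size, the exponents at $s'$ are those at $s$. For rational $s$ they must be expanded at $w=0$ if $s'>s$, and at $w=\infty$ if $s'<s$.

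Put $\varphi^\flat=\varphi+h\partial_h\varphi\in F$. Let $\mu(s)$ be the maximum of $0$ and the sizes of the $\varphi^\flat$. By the last paragraph, $\mu$ is continuous. The same approximation applies to the basis $\psi_\sigma$. Its exponents are functions of $\ep$ divided by $h$, for which $\varphi^\flat=0$. Hence
\begin{equation}\label{muzero}
\mu(s)\to0\qquad(s\to0).
\end{equation}

Let $\rho(s)$ be the spectral size of $\Theta$. We have $\rho(s)<1$, since $h\Theta$ is nilpotent at the origin. By \eqref{exponent}, the terms of $\varphi$ of size greater than $1-s$ do not involve $\ep$. So if $\rho(s)\le1-s$, then $\mu(s)\le1-s$. If $\rho(s)>1-s$, then $\mu(s)=\rho(s)$, and the leading terms of the largest $\varphi^\flat$ are constant multiples of $h^{-\rho(s)}$.

Suppose that the restriction to $\ep=0$ is irregular, of slope $\kappa>0$. Restricting the powers of $\Theta$ to $\ep=0$ shows that $\rho(s)\ge\kappa$ for all $s$. So $\mu$ is a positive constant on $(1-\kappa,1)$. We will show that $\mu$ is locally convex wherever it is positive. This contradicts \eqref{muzero}.

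\emph{Convexity.} Let $\mu(s)>0$. If $s$ is irrational, then $\mu$ is linear near $s$. Let $s$ be rational. The coefficients of $h^{-\mu(s)}$ in the $\varphi^\flat$ are algebraic functions of $w$, not all zero. The left slope of $\mu$ is minus their largest degree at $\infty$. The right slope is minus their smallest order at $0$. By the maximum principle, convexity follows if these functions are integral over $\C[w^{\pm1}]$.

To prove this we use that our module and $T^{\pm1}$ are defined over $\mathcal O=\C[w^{\pm1/e}]((h^{1/e}))$ for a suitable $e$, because linear forms are units there. Let $D$ be $T$, or a connection of positive spectral size. Divide $D$ by the power of $h$ which makes its spectral size $0$. A cyclic vector shows that the powers of $D$ are bounded. So $D$ preserves a reflexive, hence projective, lattice over $\C[w^{\pm1/e}][[h^{1/e}]]$. The reduction of $D$ modulo $h^{1/e}$ is linear. This has two consequences.
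\begin{enumerate}
\item The leading coefficients of the largest eigenvalues of $D$ are integral over $\C[w^{\pm1}]$.
\item If they are all constant multiples of a single power of $w$, then the module splits accordingly over $\mathcal O$. Indeed, distinct eigenvalues of the reduction then differ by units.
\end{enumerate}

If $\mu(s)>1-s$, the coefficients in question are constant. Otherwise write $t=h^kz(w)+\cdots$ and $\varphi=(\ep/h)(\log t+g(w))+\cdots$, where dots denote smaller terms. Then \eqref{exponent} says that $w\partial_w(\log z+g)=-g$. Hence
\[
E\varphi=(\ep/h)\bigl(k-(1-s)g\bigr)+\cdots,\qquad\varphi^\flat=(\ep/h)(k+sg)+\cdots.
\]
If $\mu(s)=1-s$, apply (1) to $\Theta$. It shows that $g$ is integral, as required.

If $\mu(s)<1-s$, then $g=-k/s$ for every exponent, so $t=C\ep^{k/s}+\cdots$ with $C$ constant. By (2) we can split the module over $\mathcal O$ according to these leading terms. Twist each summand by some $e^{(a\ep\log\ep+a'\ep)/h}$ so that $L$ is defined. This does not change the $\varphi^\flat$.

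Suppose now that the largest exponents of a summand have size greater than $\mu(s)$. Their leading terms are killed by $1+h\partial_h$, so they are constant multiples of a single $\ep^j/h$. Split by (2), applied to $L$, and twist these terms away. After finitely many steps all exponents have size at most $\mu(s)$. By (1), the coefficients of $h^{-\mu(s)}$ in $E\varphi$ and $\ep\partial_\ep\varphi$ are integral. On terms of this size $h\partial_h+s\ep\partial_\ep$ acts as $-\mu(s)$. So the coefficients in $\varphi$, and in $\varphi^\flat$, are integral too.
\end{proof}

Fix $k\ge1$. In a basis of $\cE$, consider the system
\begin{equation}\label{system}
y(X+m)=B\,y(X),\qquad y(X)\in(\C[\varpi]/\varpi^k)^r.
\end{equation}
It is an iterated extension of the system at $\ep=0$. By Propositions \ref{lattice} and \ref{regular}, it has a formal fundamental matrix $\varsigma\widehat Y$. Here $\varsigma=1+O(\hbar)$ is a scalar series which accounts for $c$ in \eqref{B}. Each column of $\widehat Y$ lies in the image of one $\pi_V$, and in a $K$-basis of $\widehat\cE$ its coordinates lie in
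\begin{equation}\label{shape}
e^{V/\hbar}\hbar^\alpha K((\hbar))[\log\hbar],\qquad\alpha\in K,
\end{equation}
after enlarging $K$. Moreover $F_\lambda\widehat Y(X)=\widehat Y(X+\lambda)$.

The matrix of \eqref{system} is holomorphic and invertible at $X=\infty$, and its only exponential factors are $e^{VX/2\pi i}$. For such a system, the series in a formal fundamental matrix are Borel summable in all directions outside a countable set, and their sums give a true fundamental matrix \cite{BF,PS}. Let $Y(X)$ be the sum in a direction close to the real axis. Choose $k_0$ so that $\varpi^{k_0}W_S$ has no pole along $\varpi=0$ relative to $\cE$. Let $C(X)$ be the matrix of $Y(X)^{-1}\varpi^{k_0}W_S(X,\varpi)$, acting on $(\C[\varpi]/\varpi^k)^r$.

\begin{proposition}\label{constants}
The ratios of the entries of $C(X)$ are rational functions of $\e(X/m)$.
\end{proposition}

\begin{proof}
By \eqref{three} we have $C(X+m)=s(X)C(X)$. So the ratios are periodic, and they extend meromorphically to $\C$. Fix a large generic irrational $X_0$, and let $R\to\infty$ in $X_0+m\Z$. Then $C(R)=S(R)C(X_0)$, where $S(R)$ is a product of values of $s$. Let $\delta>0$ be small.

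We first show that
\begin{equation}\label{lower}
|S(R)|\ge e^{-O(R)}.
\end{equation}
Let $x=1/R$. The integrand of \eqref{integral} is at least $e^{-O(R)}$ at a fixed point. Shifting the contour gives $|Z|\le e^{O(R)-c R|\operatorname{Im}\eta|}$ for some $c>0$. By Fourier inversion, $\sup|Z|\ge e^{-O(R)}$ on a fixed compact subset of the tube. By the upper bound for $Z$ and the three circles theorem, the same holds on any fixed ball in the tube.

Choose a ball on which the intertwiner for $X\mapsto X+m$, and the coordinates of $1\in\cM$ in the basis $\mathbf b$, are holomorphic at $x=0$. Relation \eqref{three} holds for all $v$, with $Xv$ held fixed, and the factor $P$ in \eqref{WS} is periodic. Iterate it from $R$ to $R'\le(1+\delta)R$. On a smaller ball we get
\[
|Z|\le|S(R')/S(R)|\,e^{O(R)}\qquad\text{at }x=1/R'.
\]
Hence $|S(R')/S(R)|\ge e^{-O(R)}$, and multiplying these bounds gives \eqref{lower}.

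Next we bound $C$ on the disc $|X-R|\le\delta R$. The entries of $\mathcal Z$ are combinations of finitely many $Z(v+k'x+l)$, with $k'$ as in Lemma \ref{window}. For each $l$, choose $k_1\in\Z^n$ and $t>0$ such that $v''+l+tk_1$ lies in the tube and $\beta\cdot k_1\ne0$ for all $\beta\in\mathfrak B$. The generators of Lemma \ref{window} satisfy a recurrence for the shift $T^{k_1}$ with coefficients in $\cR$. Apply it $\lfloor tR\rfloor$ times to reach the tube. This writes each $Z(v+k'x+l)$ as a holomorphic function of size $e^{O(R)}$, divided by $O(R)$ factors
\[
1\pm\e\bigl((n_1+\varpi\,\beta\cdot v_1)/X+\beta\cdot v''\bigr),\qquad n_1\in M^{-1}\Z,\quad n_1=O(R).
\]
Each $n_1$ occurs $O(1)$ times. Only factors with $n_1=0$ can vanish identically at $\varpi=0$, and we divide those by $\varpi$. Since $X_0$ is irrational, the product at $X=R$, $\varpi=0$ then has modulus at least $e^{-O(R)}$.

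The factors $P$ and $Y^{-1}$ have size $e^{O(R)}$, apart from a fixed periodic denominator. So there is a function $D_R(X)$ with $|D_R(R)|\ge e^{-O(R)}$ such that $D_RC$ is holomorphic and of size $e^{O(R)}$ on the disc.

Take any linear combination of the entries of $C$ which is nonzero at $X_0$. By \eqref{lower} and Jensen's formula, it has $O(R)$ zeros in the concentric disc of half the radius. Each class of zeros modulo $m$ contributes $\gg R$ of these for large $R$. Hence a nonconstant ratio, viewed as a function of $\e(X/m)\in\C^\times$, takes all but one value only finitely often. By Picard's theorem it is rational.
\end{proof}

\section{Proofs of Theorems \ref{main} -- \ref{knots}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal N$ be the set in the theorem. Let $\nu\in\widehat\Z$ be the limit of $N$ along a nonprincipal ultrafilter on $\mathcal N$. All limits below are taken along this ultrafilter. We will show that $\mathcal N$ contains all large integers in some residue class containing $\nu$. This suffices. The set of such $\nu$ is compact, so finitely many of these classes cover it, and only finitely many elements of $\mathcal N$ lie outside them.

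\emph{The choice of a conjugate.} Let $p$ be a large prime, and then let $j$ be large. Put $c_1=p^j$. Put $c_2=p^{v_p(\nu)}$ if $v_p(\nu)$ is finite, and $c_2=c_1$ otherwise. Let $c=c_1c_2$, and let $N$ range over large integers with
\begin{equation}\label{class}
N\equiv\nu\pmod{mpc}.
\end{equation}
There is an $a$ prime to $p$ such that
\[
x=\frac a{c_1}+\frac{c_2}{c_1N}
\]
has denominator exactly $N$. Indeed, if $v_p(\nu)=\infty$ we may take $a=1$. Otherwise solve $aN\equiv-c_2\pmod{c_1}$. If $c_2>1$, adjust $a$ by a multiple of $c_1/c_2$ so that $p\nmid(aN+c_2)/c_1$. Since $f_N$ has rational coefficients, $N\in\mathcal N$ if and only if $f(x)=0$.

These $x$ lie in a single class modulo $M$. Let $\Pi,\tau,\mathfrak g,e_0$ be as in Lemma \ref{limit}. Take $\gamma$ with $\gamma0=a/c_1$ from Proposition \ref{exist}. After a lattice translation, its intertwiner $W_\gamma$ maps a standard plane to $\Pi$. Write $x=\gamma(1/X)$. Then $X$ has denominator $c_2$, and by \eqref{flow},
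\[
X+\lambda=N/c,\qquad\hbar'=2\pi ic/N.
\]
In particular $X\in y+m\Z$ for a fixed $y\in[X_0,X_0+m)$. At each of the rational points $-X$, $1/X$, and $x$, the local coordinate $\ep$ equals $2\pi ic_2\varpi$.

\emph{An exact formula.} Let $\cS$ be the vector of Lemma \ref{limit}. If $c_2=1$, put $\mathbf j(y)=\cS(1/y)$. There are only finitely many such vectors, whatever $p$ and $j$ are. If $c_2\ge p$, put $\mathbf j(y)=W_S(y)\cS(-y)$. In this case $y$ avoids any given finite set when $p$ is large. So we may assume that \eqref{star0} holds for $W_S$ at $y$, and that no polar curve of $W_S$ other than $\varpi=0$ passes through $(y,0)$.

Define $\mathbf j(X+m)=B\,\mathbf j(X)$. By \eqref{star0}, $\mathbf j(X)=\varpi^{-e_1}\cdot\text{unit}\cdot J_\tau(1/X)$ with $e_1$ bounded. By \eqref{star0} and \eqref{fvalue},
\begin{equation}\label{criterion}
f(x)=0\iff\Gamma(X):=[\varpi^{e_0-e_1}]\ \mathfrak g\,W_\gamma\,\mathbf j(X)=0.
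\end{equation}

We claim that $\mathfrak gW_\gamma$ has a pole of bounded order along $\varpi=0$, independently of $\gamma$. Let $X$ run over the large integers of a class modulo $m$. The bases $J_\sigma(1/X)$ are obtained from one another by applying $B$ and multiplying by units. So relative to $\cE$, their inverse matrices have poles of bounded order. The matrix $W_\gamma$ takes these bases, up to units, to the $J_\sigma(\gamma(1/X))$. On the latter $\mathfrak g$ has order bounded below, by \eqref{bounded}. This proves the claim.

Hence \eqref{criterion} involves only a fixed power of $\varpi$ times $\mathbf j$, modulo $\varpi^k$, with $k$ independent of $p$ and $j$. This truncation solves \eqref{system}, so it equals $Y(X)\mathbf c$ for a constant vector $\mathbf c$. By Proposition \ref{constants} and Lemma \ref{limit}, after rescaling $\mathbf c$ its entries lie in
\[
a_1K(\mu_\infty)+\dots+a_tK(\mu_\infty).
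\]
Here $a_1,\dots,a_t\in\C$ do not depend on $p$ or $j$. We enlarge this list so that it also absorbs the boundedly many powers of $2\pi i$ coming from $\mathfrak g$. After enlarging $K$, we may assume that the $a_i$ are linearly independent over $\Qb$.

The function $\Gamma$ is a combination of the entries of $Y$ whose coefficients are convergent Laurent series in $1/X$. So it is the Borel sum of the corresponding formal expression $\widehat\Gamma$. If $\widehat\Gamma=0$, then $\Gamma=0$, and $\mathcal N$ contains all large $N$ satisfying \eqref{class}. We therefore suppose that $\widehat\Gamma\ne0$ and seek a contradiction.

\emph{The coefficients of $\widehat\Gamma$.} By \eqref{star}, $W_\gamma$ is a scalar series times $\Omega(\hbar',\ep')F_\lambda$, where
\[
\Omega=\sum_\sigma\omega_\sigma\psi'_\sigma\psi^*_\sigma.
\]
By Proposition \ref{lattice}, each $\Omega\pi_V$ has entries in the fraction field of $\C[[\hbar',\ep']]$. By Lemma \ref{kummer}, it is a sum of terms $\kappa_\sigma\Omega_\sigma$. Here $V_\sigma(0)=V$, the $\kappa_\sigma$ are distinct modulo $H^\times$, and the $\Omega_\sigma$ have coefficients in $H$.

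By Kummer theory each of these terms is a linear combination of conjugates of $\Omega\pi_V$ over $H$. So each $\Omega_\sigma$ lies in the same fraction field and is fixed by $\mathrm{Aut}(\C/H)$. Its expansion in the other order, in $\C((\hbar'))((\varpi))$, therefore has coefficients in $H$ as well.

Now use $F_\lambda\widehat Y(X)=\widehat Y(X+\lambda)$ and \eqref{shape}. Up to a scalar series, $\widehat\Gamma$ is a sum of terms $b\,e^{V/\hbar'}\hbar'^{\,\alpha}(\log\hbar')^l$, where $\alpha$ lies in finitely many algebraic classes modulo $\Z$ and
\begin{equation}\label{coefficient}
b\in\sum_{i}\ \sum_{V_\sigma(0)=V}a_i\kappa_\sigma H.
\end{equation}

Keep the nonzero terms of fastest growth in $N$. They share the same $\operatorname{Re}(V/2\pi i)$, $\operatorname{Re}\alpha$, and $l$, so they are indexed by pairs $(V,\beta)$ with $\beta=\operatorname{Im}\alpha$. Divide the equation $\Gamma(X)=0$ by their common size and take the limit. We get
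\begin{equation}\label{relation}
\sum_{(V,\beta)}\chi_V(c)\,c^{i\beta}\,\vartheta_\beta\,b_{V,\beta}=0,
\end{equation}
where all $b_{V,\beta}$ are nonzero, and
\[
\chi_V(c)=\lim e^{iN\operatorname{Im}(V/2\pi i)/c},\qquad\vartheta_\beta=\lim(2\pi i/N)^{i\beta}\ne0.
\]
Note that $\chi_V(c)^c=\chi_V(1)$. Call $(V,\beta)$ and $(V',\beta')$ \emph{equivalent} if $\beta=\beta'$ and $\chi_V(1)/\chi_{V'}(1)$ is algebraic. These finitely many ratios do not depend on $p$. We put the algebraic ones in $K$ before choosing $p$.

\emph{Separating the classes.} We claim that for large $j$ each equivalence class contributes zero to \eqref{relation}. Let $a_1',\dots,a_u'$ be a $\Qb$-basis for the span of the $\vartheta_\beta a_i$. Choose one pair $(V,\beta)$ from each class. It is enough to show that the numbers $\chi_V(c)c^{i\beta}a'_i$ are linearly independent over $\Qb$.

Let $\partial$ be a derivation with constant field $\Qb$ on the algebraic closure of the field generated by the $a_i'$, $\chi_V(1)$, and $p^{i\beta}$. Write $c=p^{j'}$. The logarithmic derivative of $\chi_V(c)c^{i\beta}$ is
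\[
d_{V,\beta}=\frac1c\,\frac{\partial\chi_V(1)}{\chi_V(1)}+j'\,\frac{\partial p^{i\beta}}{p^{i\beta}}.
\]
By the Gelfond--Schneider theorem, $p^{i(\beta-\beta')}$ is transcendental when $\beta\ne\beta'$. So distinct classes give distinct linear forms in $(1/c,j')$.

The Wronskian of our numbers is a nonzero factor times a fixed polynomial in $1/c$ and $j'$. The top homogeneous part of this polynomial is a confluent Vandermonde determinant. Up to sign it is a power of the Wronskian of the $a_i'$ times $\prod(d_{V,\beta}-d_{V',\beta'})^{u^2}$, which is not zero. A nonzero polynomial does not vanish at $(p^{-j'},j')$ for large $j'$. This proves the claim.

Finally, take one class which occurs in \eqref{relation}, with representative $(V_0,\beta)$. It gives
\[
\sum_V\frac{\chi_V(c)}{\chi_{V_0}(c)}\,b_{V,\beta}=0.
\]
Each ratio is a $c$th root of an element of $K$, so it lies in $H$. The $a_i$ are linearly independent over $\Qb$. By Lemma \ref{kummer}, radicals $\kappa_\sigma$ belonging to different $V$ are distinct modulo $H^\times$. Radicals which are distinct modulo $H^\times$ are linearly independent over $H$. Hence the spaces \eqref{coefficient} for different $V$ form a direct sum, and every $b_{V,\beta}$ in the class is zero. This is the desired contradiction.
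\end{proof}

\begin{proof}[Proof of Theorem \ref{cong}]
Multisums are stable under multiplication by $N$ and by the summation variables, since these factors can be written as sums over an extra variable. They are therefore stable under $q\,d/dq$. Indeed, the derivative of a Pochhammer symbol or its reciprocal is a sum over the factor being differentiated, and the remaining factors form two Pochhammer symbols. Now apply Theorem \ref{main} to $(q\,d/dq)^i(f-g)$ for $0\le i<k$, and intersect the resulting sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{habiro}]
By Theorem \ref{main}, the difference of the two elements vanishes at all roots of unity whose order is large and lies in a certain class modulo some integer $m$. Take such an order $N$ and a prime $p\equiv1\pmod m$. Then the difference vanishes at all orders $Np^j$. It is zero by the theorem of Habiro quoted in the introduction.
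\end{proof}

\begin{proof}[Proof of Theorem \ref{knots}]
The $R$-matrix state sum expresses the colored Jones polynomial of a link as a $q$-hypergeometric sum over the lattice points of a polytope which depends linearly on the colors \cite{GL}. So $\langle\mathcal K\rangle_N$ is given by a multisum. It is also the value of an element of the Habiro ring which equals $1$ at $q=1$ \cite{Ha2,HL}. The first assertion follows from Theorem \ref{habiro}.

By the surgery formula, the Witten--Reshetikhin--Turaev invariant at an $N$th root of unity is a nonzero factor times a sum of colored Jones polynomials with colors less than $N$, weighted by quantum integers and quadratic powers. This is a multisum in a primitive $4N$th root of unity, so Theorem \ref{main} applies. For an integral homology sphere the invariant is the value of an element of the Habiro ring which equals $1$ at $q=1$ \cite{Ha2}. As in the proof of Theorem \ref{habiro}, it cannot vanish on a progression.
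\end{proof}

\end{document}
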